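\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\sN}{\mathcal N}
\newcommand{\sP}{\mathcal P}
\newcommand{\sB}{\mathcal B}
\newcommand{\sG}{\mathcal G}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sM}{\mathcal M}
\newcommand{\hh}{\mathfrak h}
\newcommand{\rr}{\mathfrak r}
\newcommand{\cc}{\mathsf c}
\newcommand{\sss}{\mathsf s}
\newcommand{\BB}{\mathsf B}
\newcommand{\tu}{\tilde u}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark*}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
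\allowdisplaybreaks

\begin{document}

\title[A two-term P\'olya inequality]{A Two-Term P\'olya Inequality and the
Asymptotic Optimality of the Ball in High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in high dimension Weyl's two-term formula for the ball is an upper
bound for the Dirichlet counting function of every open set of the same volume.
The bound holds at all energies where the second term is a small fraction of the
first, and it loses only a factor in the second term that tends to one as the
dimension grows. No regularity or dynamical assumption is made. In particular,
the ball minimizes large Dirichlet eigenvalues to second order, up to the same
factor, and every limit of minimizers has nearly the perimeter of the ball or less.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{P\'olya's conjecture and the second Weyl term}
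Let $\Omega\subset\R^n$ be an open set of finite positive measure, with Dirichlet
eigenvalues $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$. Write
\[
\sN^D_\Omega(\lambda)=\#\{k:\lambda_k(\Omega)<\lambda\},\qquad
L_{0,n}=\frac{\omega_n}{(2\pi)^n},
\]
where $\omega_n$ is the volume of the unit ball. P\'olya \cite{Pol54} conjectured that
\begin{equation}\label{polya}
\sN^D_\Omega(\lambda)\le L_{0,n}|\Omega|\lambda^{\frac n2},\qquad\forall\lambda>0 .
\end{equation}
Behind the conjecture lies Weyl's two-term formula
\begin{equation}\label{weyl}
\sN^D_\Omega(\lambda)=L_{0,n}|\Omega|\lambda^{\frac n2}
-\tfrac14L_{0,n-1}|\partial\Omega|\lambda^{\frac{n-1}2}+o(\lambda^{\frac{n-1}2}).
\end{equation}
Ivrii \cite{Ivr80} proved it for smooth domains, such as balls, whose periodic
billiard orbits have measure zero.

He, Jiang, Lin and Wang \cite{HJLW26} proposed to strengthen P\'olya's
inequalities by a term of order $\lambda^{(n-1)/2}$, valid at all energies. They
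call the results the ENP (Neumann) and EDP (Dirichlet) inequalities, and verify
them for several special classes of domains. Formula \eqref{weyl} and the
isoperimetric inequality suggest what the best universal term should be: that of
the ball $\Omega^*$ with the same volume as $\Omega$. Our main result confirms this
for the Dirichlet problem, asymptotically in the dimension.

\begin{theorem}\label{main}
For every $\delta\in(0,1)$ there are $n_0$ and $c>0$, depending only on $\delta$,
with the following property. If $n\ge n_0$, then for every open set
$\Omega\subset\R^n$ of finite measure and every $\lambda>0$,
\[
\sN^D_\Omega(\lambda)\le L_{0,n}|\Omega|\lambda^{\frac n2}
-\min\Big(\frac{1-\delta}{4}L_{0,n-1}|\partial\Omega^*|\lambda^{\frac{n-1}2},\
cL_{0,n}|\Omega|\lambda^{\frac n2}\Big).
\]
\end{theorem}

The ball shows that $1-\delta$ cannot be replaced by a number larger than $1$.
Some cap on the remainder is necessary, since the two-term expression is negative
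for small $\lambda$. For $n\ge n_0$ the theorem contains \eqref{polya}. Together
with the Faber--Krahn inequality, it also gives the EDP inequality for every $\Omega$.

Theorem \ref{main} is deduced from a bound that sees the shape of $\Omega$.

\begin{definition}
Let $(X_s)_{0\le s\le t}$ be the Brownian bridge from $0$ to $0$ in $\R^n$, with
generator $\Delta$. For an integer $j\ge2$, the \emph{exit volume} of $\Omega$ is
\begin{align*}
\sP_j(\Omega,t)&=\int_\Omega\mathbb P\big(x+X_{it/j}\notin\Omega
\text{ for some }1\le i<j\big)\,dx\\
&=|\Omega|-(4\pi t)^{\frac n2}\tr\big(1_\Omega e^{t\Delta/j}1_\Omega\big)^j .
\end{align*}
\end{definition}

\begin{theorem}\label{exit}
Let $j\ge2$ and $\delta\in(0,1)$. If $n\ge n_0(j,\delta)$, then for every open set
$\Omega\subset\R^n$ of finite measure and every $\lambda>0$,
\[
\sN^D_\Omega(\lambda)\le L_{0,n}\lambda^{\frac n2}
\Big(|\Omega|-(1-\delta)\,\sP_j\big(\Omega,\tfrac n{2\lambda}\big)\Big).
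\]
\end{theorem}

\subsection{Consequences for optimal shapes}
Let $\lambda_k^*$ be the infimum of $\lambda_k(\Omega)$ over open sets of volume
one, and let $\mathbb B$ be the ball of volume one. Set $W_k=(k/L_{0,n})^{2/n}$.
Colbois and El Soufi \cite{CE14} showed that \eqref{polya} is equivalent to
$\lambda_k^*\sim W_k$. A finer question, going back to Antunes and Freitas
\cite{AF13}, is whether minimizers approach the ball as $k\to\infty$, so that
$\mathbb B$ also gives the second term of $\lambda_k^*$. Results of this kind are
known for rectangles \cite{AF13}, under a perimeter constraint \cite{BF13}, and
for Riesz means on convex sets \cite{FL26}. The next statement concerns individual
eigenvalues and arbitrary sets. Here $\Per$ is the De Giorgi perimeter.

\begin{corollary}\label{shapes}
Let $\delta\in(0,1)$ and $n\ge n_0(\delta)$.
\begin{enumerate}
\item $\displaystyle\liminf_{k\to\infty}
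\frac{\lambda_k^*-W_k}{\lambda_k(\mathbb B)-W_k}\ge1-\delta$.
\item Suppose that $|\Omega_k|=1$ and $\lambda_k(\Omega_k)\le\lambda_k(\mathbb B)$.
If a subsequence of $(\Omega_k)$ converges locally in measure to $\Omega_\infty$,
then $\Per(\Omega_\infty)\le(1+\delta)|\partial\mathbb B|$.
\item Every open set $\Omega$ of finite measure satisfies
\[
\liminf_{\lambda\to\infty}\lambda^{-\frac{n-1}2}
\big(L_{0,n}|\Omega|\lambda^{\frac n2}-\sN_\Omega^D(\lambda)\big)
\ge\frac{1-\delta}4L_{0,n-1}\Per(\Omega).
\]
\end{enumerate}
\end{corollary}

\begin{remark*}
We do not compute $n_0$, which would be very large. The method does not reach
$\delta=0$ in a fixed dimension. It says nothing about low dimensions or about the
Neumann problem.
\end{remark*}

\subsection{Earlier work and the method}
Inequality \eqref{polya} has been established for
\begin{itemize}
\item tiling domains \cite{Pol61}, and balls \cite{FLPS23};
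\item certain products \cite{Lap97,HW26};
\item certain domains with small holes \cite{JL26,HJLW26};
\item bounded simply connected planar domains (Tang and Wang \cite{TW26a}; see
\cite{TW26b} for the Neumann case).
\end{itemize}
For arbitrary sets, the bounds of Berezin \cite{Ber72} and Li--Yau \cite{LY83} give
\eqref{polya} with a larger leading coefficient, as does the refinement \cite{WX26}.
For a fixed smooth domain and $\lambda\to\infty$, half of the second term in
\eqref{weyl} follows from Safarov and Filonov \cite{SF10} without a dynamical
assumption; see the introduction of \cite{TW26a}.

In high dimension every set varies slowly, on average, in some three directions.
We treat one of these as a time variable and count eigenvalues by the matrix
Pr\"ufer transformation \cite{Atk64}. This gives the exact Weyl term, with errors
proportional to a nonlocal perimeter. Two constructions make those errors a small
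multiple of that perimeter. An isometry softens the walls of $\Omega$
(\S\ref{sec:iso}), and a change of unknown makes very small holes pay for their
volume (\S\ref{sec:count}). What remains is a Riesz mean of the slices of
$\Omega$, which we compare with $\sP_j$.

Several ideas are borrowed. Bounding a counting function by the total phase of a
monotone unitary path is central to \cite{TW26a}, for a different path. Treating
transverse variables as operator-valued coefficients comes from \cite{Lap97,LW00}.
The isometry is a variant of IMS localization. The identity in Lemma \ref{laplace}
is a sum rule in the spirit of \cite{HS97}. Symmetrizing heat traces goes back to
Luttinger \cite{Lut73}, and the lower semicontinuity argument in \S\ref{sec:end}
is of the kind used in \cite{BBM01}.

\subsection*{Plan of the paper}
General inequalities are collected in \S\ref{sec:pre}, and estimates for the slices
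in \S\ref{sec:slices}. The isometry is built in \S\ref{sec:iso} and applied in
\S\ref{sec:count}. Theorem \ref{exit} is proved in \S\ref{sec:exit}, and Theorem
\ref{main} and Corollary \ref{shapes} in \S\ref{sec:end}.

\smallskip
\noindent\textbf{AI-use statement.} This paper was written by an AI system. Its
proofs have not been machine-checked.

\section{Inequalities for negative indices and traces}\label{sec:pre}

\begin{lemma}\label{prufer}
Let $\sB(s)\ge0$, $s\in\R$, be operators on a separable Hilbert space $\mathcal H$
with $\int\tr\sB\,ds<\infty$. For compactly supported
$\varphi\in H^1(\R;\mathcal H)$, set
\[
\mathfrak p(\varphi)=\sup_\psi\int\big(2\re\langle\psi,\dot\varphi\rangle
-\langle\psi,\sB\psi\rangle-\langle\varphi,\sB\varphi\rangle\big)\,ds,
\]
where $\psi$ is bounded and compactly supported. If $\mathfrak p<0$ on
$\mathcal V\setminus\{0\}$ for a finite-dimensional space $\mathcal V$, then
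$\dim\mathcal V\le\frac1\pi\int\tr\sB\,ds$.
\end{lemma}

\begin{proof}
Replace $\varphi,\sB$ by $Q\varphi,Q\sB Q$, where $Q$ is a finite-rank projection.
The supremum of the first two terms does not increase. The third term converges as
$Q\uparrow1$, uniformly on the unit sphere of $\mathcal V$. So we may assume
$\dim\mathcal H<\infty$ and that all supports lie in $[0,s_0]$. Adding a small
constant to $\sB$ on this interval, we may assume $\sB$ uniformly positive. Then
$\mathfrak p=\int\langle\dot\varphi,\sB^{-1}\dot\varphi\rangle
-\langle\varphi,\sB\varphi\rangle$. By min--max, $\dim\mathcal V$ is at most the
number of eigenvalues $\mu\in(0,1)$ of
\[
\dot\varphi=\mu\sB\psi,\qquad\dot\psi=-\mu\sB\varphi,\qquad\varphi(0)=\varphi(s_0)=0 .
\]
The vectors $\psi\pm i\varphi$ evolve by the unitaries $U_\pm(s)$ generated by
$\pm i\mu\sB$. Hence eigenfunctions correspond to fixed vectors of
$W(\mu)=U_-(s_0)^{-1}U_+(s_0)$. We have $W(0)=1$ and
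\[
-iW^{-1}\partial_\mu W=H_++W^{-1}H_-W>0,\qquad
H_\pm=\int_0^{s_0}U_\pm^*\sB U_\pm\,ds .
\]
Thus the eigenphases start at $0$, increase strictly, and have sum
$2\int\tr\sB$ at $\mu=1$. They cross $2\pi\mathbb N$ at most
$\frac1\pi\int\tr\sB$ times.
\end{proof}

\begin{lemma}\label{BS}
\textup{(a)} Let $\varsigma\ge0$ be injective on $\mathcal H$. The form
$\|\dot u\|^2+\|\varsigma u\|^2-\|Z(s)u\|^2$ on $L^2(\R;\mathcal H)$ has negative
index at most $\frac12\int\|Z\varsigma^{-1/2}\|_{\HS}^2\,ds$.

\textup{(b)} The form $\|\nabla u\|^2+\|u\|^2-\|Z(y)u\|^2$ on
$L^2(\R^3;\mathcal H)$ has negative index at most $C\int\tr|Z|^4\,dy$.
\end{lemma}

\begin{proof}
Use the trace of the Birman--Schwinger operator in (a), and the trace of its square
in (b).
\end{proof}

We also use three standard facts. For self-adjoint $A,A'$ and Lipschitz $g$,
\begin{equation}\label{lip}
\|g(A)X-Xg(A')\|_{\HS}\le\mathrm{Lip}(g)\,\|AX-XA'\|_{\HS}.
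\end{equation}
For $g\in C_c^\infty$, Duhamel's formula gives the same bound in every Schatten
norm, with a constant $C_g$. If $g$ is convex, $g(0)=0$ and $0\le X\le1$, then
\cite{Ber72}
\begin{equation}\label{berezin}
\tr g(X^{1/2}AX^{1/2})\le\tr Xg(A).
\end{equation}
If $X$ is a projection, $g(0)=0$ and $g''$ is bounded, then \cite{LS96}
\begin{equation}\label{LS}
|\tr Xg(A)-\tr g(XAX)|\le\tfrac12\|g''\|_\infty\|(1-X)AX\|_{\HS}^2 .
\end{equation}

\section{Estimates for the slices}\label{sec:slices}

\subsection{Notation}
Until the end of \S\ref{sec:exit}, $j$ and $\delta$ are fixed and $\Omega$ is
bounded. By scaling we take
\[
\lambda=E:=\frac n{4j},\qquad t:=\frac n{2E}=2j .
\]
We use three parameters, chosen in this order: $M$ large, $\eta$ small, $S$ large.
Then we let $n\to\infty$.

The letter $C$ denotes constants that depend only on $j$, $\delta$ and the
exponents or functions displayed. Further dependence is shown by subscripts. The
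symbols $O(\cdot)$ and $o(1)$ refer to $n\to\infty$ and may depend on $M,\eta,S$.
All estimates are asserted for large $n$, uniformly in $\Omega$.

Let $\chi=1_\Omega$ and
\[
\epsilon=\int|\hat\chi(\zeta)|^2\frac{|\zeta|^2}{1+|\zeta|^2}\,d\zeta .
\]
Keeping only one time of the bridge, we get
\begin{equation}\label{epsP}
\epsilon\le C\sP_j(\Omega,t).
\end{equation}
Write $x=(y,z)\in\R^3\times\R^m$, where $m=n-3$ and $y=(y_1,y')$. The average of
$|\zeta_y|^2/(1+|\zeta_z|^2)$ over rotations of $\zeta$ is at most
$\min(3|\zeta|^2/n,\,3/(n-5))$. After a rotation we may therefore assume
\begin{equation}\label{generic}
\int|\hat\chi|^2\frac{|\zeta_y|^2}{1+|\zeta_z|^2}\,d\zeta\le\frac{C\epsilon}n .
\end{equation}

Let $\hh=L^2(\R^m)$ and $K=E+\Delta_z$, with symbol $K(\xi)=E-|\xi|^2$. Put
$w=L_{0,m}E^{m/2}$. Under the measure $w^{-1}(2\pi)^{-m}d\xi$, the variable
$k=K(\xi)$ has density $\frac m{2E}(1-k/E)_+^{m/2-1}$. This density tends to
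$te^{-tk}$. It is at most $te^{-tk/2}$ for $k>0$ and at most $te^{t|k|}$ for $k<0$.
On each sphere $K=k\ge-S$, the mean of $(\xi\cdot e)^2$ is at most $1$ for every
unit vector $e$.

A \emph{field} is an operator-valued function $X(y)$ on $\R^3$. We regard $\chi$ as
a field of projections on $\hh$. Set
\[
\Tr X=\frac1{w\epsilon}\int\tr X(y)\,dy,\qquad\|X\|_p=(\Tr|X|^p)^{1/p},
\]
and let $\|X\|$ be the supremum of the operator norms. H\"older's inequality and
complex interpolation hold for these norms. If $X(y)$ is obtained by multiplying
the Fourier kernel of $\chi(y,\cdot)$ by $\mathsf k(\xi,\xi')$, then
\begin{equation}\label{HSformula}
\|X\|_2^2=\frac1{(2\pi)^mw\epsilon}\iint|\hat\chi(\zeta)|^2\,
|\mathsf k(\xi,\xi+\zeta_z)|^2\,d\xi\,d\zeta .
\end{equation}

Fix a smooth function $a\ge0$, vanishing on $(-\infty,-2]$, such that $b=a^2$ satisfies
\begin{equation}\label{defb}
k\le b(k)-1\le\max(k,-\tfrac12).
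\end{equation}
We also write $a$ for $a(K)$, and we put
\[
B=b(K),\qquad\Lambda=1+B,\qquad P=1(K>-S),\qquad T=P\chi P .
\]
Let $\sG$ be the class of locally Lipschitz functions that vanish on $(-\infty,-2]$
and whose derivative has polynomial growth. We call a field $Y$ \emph{admissible}
if $\|Y\|\le C$ and $\|[Y,g(K)]\|_2\le C_g$ for all $g\in\sG$. We call $X$
\emph{localized} if
\[
\|\Lambda^NX\Lambda^N\|_p\le C_{N,p}\qquad(N\ge0,\ 2\le p<\infty),
\]
and \emph{small} if all these norms are $o(1)$. If
$\|\Lambda^{-N_0}X\Lambda^{-N_0}\|\le C$ for some $N_0$, then by the three lines
theorem it suffices to check $p=2$.

\subsection{Commutator estimates}

\begin{lemma}\label{calculus}
Let $g\in\sG$.
\begin{enumerate}
\item[(a)] The fields $\chi$, $P$, $T$ are admissible. So are Lipschitz functions of
admissible self-adjoint fields.
\item[(b)] If $Y$ is admissible, then $[Y,g(K)]$ is localized. Multiplication by $Y$
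or by $g(K)$ preserves localized fields and small fields.
\item[(c)] $(T-T^2)g(K)$ is localized, and $\Tr(T-T^2)|g(K)|^2\le C_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In \eqref{HSformula} for $[\chi,g(K)]$, symmetry lets us assume
$K(\xi)\ge K(\xi+\zeta_z)$. Then $\mathsf k$ vanishes unless $K(\xi)>-2$, and
\[
|\mathsf k|\le C(3+K(\xi))^N\min\big(1,\big|2\xi\cdot\zeta_z+|\zeta_z|^2\big|\big).
\]
So the $\xi$-integral is at most $C(2\pi)^mw\min(1,|\zeta_z|^2)$. The remaining
claims follow from this and \eqref{lip}.

(b) For $G(k)=C(k+2)_++C(k+2)_+^l$ with $l$ large,
\[
(1+b(k))^N(1+b(k'))^N|g(k)-g(k')|\le|G(k)-G(k')|.
\]
Hence $\|\Lambda^N[Y,g(K)]\Lambda^N\|_2\le\|[Y,G(K)]\|_2$. For products, write
$\Lambda^NY=Y\Lambda^N+[\Lambda^N,Y]$ and use H\"older's inequality.

(c) We have $T-T^2=P\chi(1-P)\chi P$ and $(1-P)\chi g(K)=(1-P)[\chi,g(K)]$.
\end{proof}

\begin{lemma}\label{slow}
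For every $N$ the following hold.
\begin{enumerate}
\item[(a)] $\|\Lambda^NP(\nabla_y\chi)(1+K_-)^{-1/2}\|_2=O(n^{-1/2})$. In particular
$\|\Lambda^N\nabla T\Lambda^N\|_2=O(n^{-1/2})$.
\item[(b)] $\|\Lambda^N(T(\cdot+h)-T)\Lambda^N\|_1=O(1)$ for $|h|\le\sqrt n$.
\item[(c)] $\|[T,B]\|_1=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\zeta\in\R^m$ and $e=\zeta/|\zeta|$,
\begin{equation}\label{zeta}
|\zeta|^2\le2K_-(\xi+\zeta)+2K_+(\xi)+4(\xi\cdot e)^2 .
\end{equation}
Combine this with \eqref{HSformula} and \eqref{generic}.

(b) Multiplication by $u\in L^1(\R^m)$ between two Fourier multipliers $g_1,g_2$ has
trace norm at most $(2\pi)^{-m}\|u\|_{L^1}\|g_1\|_{L^2}\|g_2\|_{L^2}$. By \eqref{generic},
\[
\|\chi(\cdot+h)-\chi\|_{L^1}\le\int|\hat\chi|^2\min(4,|h|^2|\zeta_y|^2)\le C\epsilon .
\]

(c) Let $u=e^{\Delta_z}\chi$ and $u_1=3u^2-2u^3$. Then
$\int u(1-u)+\|\chi-u\|_{L^1}\le C\epsilon$. Also $|\nabla_zu|\le C$, since each
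directional derivative is bounded by an absolute constant. Therefore
$\|\chi-u_1\|_{L^1}+\|\nabla_zu_1\|_{L^1}\le C\epsilon$.

The trace norm bound in (b) gives $\|P[\chi-u_1,K]P\|_1=O(1)$. Next,
$[K,u_1]=\nabla\cdot\mathbf v+\mathbf v\cdot\nabla$ with $\mathbf v=\nabla_zu_1$.
The operator $P\mathbf v\cdot\nabla P$ is an integral over $z$ of rank-one
operators of norm $O(w)|\mathbf v(z)|$, because only one component of $\xi$ enters
at each $z$. Hence $\|[T,K]\|_1=O(1)$. Finally, on the range of $P$, the operator
$B-K-1$ is a $C_c^\infty$ function of $K$.
\end{proof}

\subsection{Freezing the slices}
Tile $\R^3$ by cubes $Q$ of side $\ell=n^{1/4}$. Let $\sM$ be the set of points
within $2\sqrt\ell$ of their faces. By averaging, we can position the tiling so that
\begin{equation}\label{margin}
\|1_\sM[T,B]\|_2+\|1_\sM(T-T^2)B\|_2=o(1).
\end{equation}
Let $Q^\circ$ consist of the points of $Q$ at distance at least $\sqrt\ell$ from
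$\partial Q$. Take a partition of unity $(\alpha_Q)$ made of translates of one
function, with $\alpha_Q=1$ on $Q^\circ$, supported within $\sqrt\ell$ of $Q$, and
with $|\nabla\alpha_Q|\le C\ell^{-1/2}$. Put
\[
\bar T=\sum_Q\alpha_Q\,\frac1{|Q|}\int_QT(y)\,dy .
\]
This field is constant on each $Q^\circ$. It is an average of values of $T$ at
distance $O(\ell)$, with a doubly stochastic kernel. So $\bar T$ is admissible, and
Lemma \ref{slow} gives
\begin{equation}\label{barT}
\begin{gathered}
T-\bar T\text{ is small},\qquad\|[\bar T,B]\|_1=O(1),\\
\|\nabla\bar T\|+\|\Lambda^N\nabla\bar T\Lambda^N\|_p=o(1)\quad(1\le p<\infty).
\end{gathered}
\end{equation}
In particular, $(\bar T-\bar T^2)g(K)$ is localized for $g\in\sG$.

\section{Construction of the isometry}\label{sec:iso}

\subsection{The definition}
Choose smooth $c_1,c_2:[0,1]\to[0,1]$ with $c_1^2+c_2^2=1$ and $|c_1'|\le C$, such that
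\[
c_1=0\text{ on }[0,\tfrac12],\qquad c_1=1\text{ on }[1-\eta,1],\qquad
c_1(\tau)^2\le\tau\text{ on }[0,1-2\eta].
\]
Choose a smooth $\varpi:[0,1]\to[0,1]$, equal to $0$ on $[0,1-3\eta]$ and to $1$ on
$[1-2\eta,1]$, with $|\varpi'|\le C/\eta$. Put $\varrho(\tau)=(1-\tau)\varpi(\tau)$. Then
\begin{equation}\label{rho}
0\le\varrho\le3\eta,\qquad|\varrho'|\le C,\qquad c_1^2\le\tau+\varrho\le1 .
\end{equation}
The operator $\varrho(T)$ records holes in $\Omega$ that are too small to act as walls.

On $\hh_P=P\hh$ define
\[
\cc=c_1(\bar T),\quad\sss=c_2(\bar T),\quad\BB=\cc B\cc,\quad\kappa=\BB-1,\quad
V=(\cc,\sss):\hh_P\to\hh_P^2,
\]
and
\[
\Gamma=(B\oplus0)V-V\BB=(\sss^2B\cc,\,-\cc\sss B\cc).
\]
The map $V$ is an isometry, and $V^*(B\oplus0)V=\BB$. Since $\Omega$ is bounded,
$\cc$, $1-\sss$ and $\Gamma$ have finite rank and vanish for large $|y|$.

\begin{lemma}\label{Gamma}
$\Gamma$ is localized, with constants depending on $\eta$. Moreover
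$\|\Gamma\|_1=O(1)$ and $\|1_\sM\Gamma\|_2=o(1)$.
\end{lemma}

\begin{proof}
Write $\sss B\cc=\sss\cc B+\sss[B,\cc]$, and note that $c_1c_2$ is a smooth multiple
of $\tau-\tau^2$. Lemma \ref{calculus}, \eqref{margin} and \eqref{barT} give the
first and last claims. For the second, write $\sss\cc=g_1g_2$, where $g_1,g_2$ are
$C_c^\infty(0,1)$ functions of $\bar T$. Then
$g_1g_2B=(g_1a)(ag_2)+g_1[g_2,B]$, and \eqref{barT} applies.
\end{proof}

Let $R=\lfloor\log n\rfloor$ and $R_1=R^{1/20}$. Denote by $\BB_Q,\Gamma_Q$ the values
of $\BB,\Gamma$ on $Q^\circ$, and let $\Theta_Q=1(\BB_Q\le R_1)$. Let $\mathcal K_0$ be
the spectral subspace of $|\Gamma_Q\Theta_Q|$ above $1/R_1$, and set
\[
\mathcal K_i=\mathcal K_0+\BB_Q\mathcal K_0+\dots+\BB_Q^i\mathcal K_0 .
\]
These spaces lie in the range of $\Theta_Q$. Let $\mathsf P_{Q,i}$ be the projection
onto $\mathcal K_i$. Let $\mathsf P_*$ be the field equal to $\mathsf P_{Q,R}$ on each
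$Q^\circ$ and to zero elsewhere. By Lemma \ref{Gamma},
\begin{equation}\label{rank}
\Tr\mathsf P_*\le(R+1)R_1\|\Gamma\|_1=O(RR_1).
\end{equation}

Choose smooth $\beta_Q$ with values in $[0,1]$, supported in $Q^\circ$, equal to $1$
on $Q\setminus\sM$, and with $|\nabla\beta_Q|\le C\ell^{-1/2}$. For $y\in Q$ put
\[
\vartheta=\frac{\pi\beta_Q(y)}{2R}\sum_{i<R}\mathsf P_{Q,i},\qquad
U=(V\cos\vartheta,\ \sin\vartheta):\ \hh_P\to\hh':=\hh_P^2\oplus\bigoplus_Q\hh_P ,
\]
where the last entry lies in the summand labelled $Q$. Then $U$ is a field of
isometries. Define
\[
\Pi=UU^*,\qquad B'=B\oplus0\oplus\bigoplus_Q\BB_Q,\qquad K'=B'-1 .
\]
The operator $K'$ \emph{does not depend on $y$}. For a field $Z$ on $\hh'$, put
$[Z]=\|Z(1+B')\|_2+\|Z\|_4$. For a field $Z$ on $\hh_P$, put $[Z]=[ZU^*]$.

\begin{proposition}\label{iso}
Let $D=B'U-U\BB$ and $I=U^*B'U-\BB$.
\begin{enumerate}
\item[(a)] $\|D\|_p=o(1)$ for $\frac54\le p\le4$.
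\item[(b)] For fields on $\hh_P$,
\[
[Z]\le C\|Z\|_4+C\min\big(\|Z(1+\BB)\|_2,\|Z\Lambda\|_2\big).
\]
\item[(c)] $|I|\le CR_1R^{-2}\mathsf P_*$, and $[R_1^{1/2}R^{-1}\mathsf P_*]=o(1)$.
\item[(d)] $\|\nabla U\|+[\nabla U]=o(1)$. Each $\partial_{y_i}U$ factors as
$Z_1^*Z_2$ with $[Z_1]+[Z_2]=o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We have
\[
D=\big(\Gamma\cos\vartheta+V[\BB,\cos\vartheta],\ [\BB,\sin\vartheta]\big).
\]
The operator $\BB_Q$ is block tridiagonal for the decomposition into the spaces
$\mathcal K_i\ominus\mathcal K_{i-1}$. On these spaces $\vartheta$ is scalar, and it
changes by at most $\pi/2R$ from one to the next. So both commutators act on
$\mathcal K_R$ and have norm at most $CR_1/R$. By \eqref{rank}, their $p$-norms are
$o(1)$.

Outside $\sM$, $\cos\vartheta$ vanishes on $\mathcal K_0$. Hence
\[
\|\Gamma\cos\vartheta\|_2^2\le\|1_\sM\Gamma\|_2^2+R_1^{-1}\|\Gamma\|_1
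+R_1^{-2}\|\Gamma\BB\|_2^2=o(1).
\]
Interpolate with $\|\Gamma\|_1+\|\Gamma\|_8=O(1)$.

(b) Use $U^*B'=\BB U^*+D^*$, $\BB=B\cc^2+[\cc,B]\cc$ and H\"older's inequality.

(c) We have $I=\cos\vartheta\,\BB\cos\vartheta+\sin\vartheta\,\BB\sin\vartheta-\BB$.
Its blocks are those of $\BB_Q$ multiplied by $\cos(\vartheta_i-\vartheta_{i'})-1$.
This factor vanishes on the diagonal and is $O(R^{-2})$ next to it. Now use (b) and
\eqref{rank}.

(d) The supports of $\nabla\bar T$ and $\vartheta$ do not overlap. On the first,
$\partial U=\partial V$. Expand $\partial\cc$ and $\partial\sss$ by Duhamel's formula,
and commute $\Lambda$ through the factors $e^{is\bar T}$. Lemma \ref{calculus}(b) and
\eqref{barT} show that $X=(1+B')\,\partial U\,\Lambda$ satisfies
$\|X\|_1+\|X\|_2=o(1)$. Use the polar decomposition to write $X=X_1^*X_2$ with
$\|X_i\|_{2p}^2=\|X\|_p$. Take $Z_1=X_1(1+B')^{-1}$ and $Z_2=X_2\Lambda^{-1}$.

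On the second support, $\partial U=\partial U\,\mathsf P_*$ has norm
$O(\ell^{-1/2})$, and
\[
\|B'\partial U\|_2\le C\ell^{-1/2}\big(R_1\|\mathsf P_*\|_2+\|\Gamma\|_2\big).
\]
Take $Z_1=\ell^{1/4}\partial U^*$ and $Z_2=\ell^{-1/4}\mathsf P_*$. The same bounds,
with (b), give $[\nabla U]=o(1)$.
\end{proof}

\subsection{Spectral consequences}
On $\mathcal H=L^2(\R^2_{y'};\hh')$ let $A=K'+\Delta_{y'}$. This operator has no
kernel. Put
\[
\sigma=A_+^{1/2},\qquad\varsigma=A_-^{1/2},\qquad P_\pm=1(\pm A>0).
\]
We write $\nu$ for the frequency dual to $y'$. For operators $Z(y_1)$ on $\mathcal H$, set
\[
\{Z\}^2=\frac1{w\epsilon}\int\big\|Z\,|A|^{-1/4}\big\|_{\HS}^2\,dy_1 .
\]
A field $X$ acts on $\mathcal H$ by multiplication, and for $g\ge0$,
\begin{equation}\label{nuint}
\frac1{w\epsilon}\int\|Xg(A)^{1/2}\|_{\HS}^2\,dy_1
=\frac1{4\pi}\Tr X\Big(\int_0^\infty g(K'-s)\,ds\Big)X^* .
\end{equation}
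Finally, let $F(k)=k_+^{3/2}$, $g_0(k)=\min(k_+,1)$ and $\Xi=U\varrho(T)U^*$.

\begin{proposition}\label{spec}
\begin{enumerate}
\item[(a)] $\{[\sigma,\Pi]\}=o(1)$.
\item[(b)] $\Tr\Pi F(K')\le\Tr F(\kappa)+o(1)$.
\item[(c)] $\Tr\Xi B'^2\le C$, and
$\Tr\Xi K'_+\ge\Tr\varrho(T)g_0(K)^2-C\sqrt\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_s=e^{isB'}U-Ue^{is\BB}$. Then $\|X_s\|\le2$ and $\|X_s\|_p\le|s|\|D\|_p$.
Using $p=2$ for $s\le1$ and $p=\frac54$ for $s\ge1$, we get
\begin{equation}\label{moment}
\int_0^\infty s^{-5/2}\|X_s\|_2^2\,ds=o(1).
\end{equation}

(b) Up to a constant factor, \eqref{moment} is the integral of $|k-k'|^{3/2}$ against
$\Tr\,1_{dk}(\kappa)U^*1_{dk'}(K')U$. Integrate the inequality
\[
F(k')\le F(k)+F'(k)(k'-k)+C|k-k'|^{3/2}
\]
against this measure. The linear term gives $\Tr F'(\kappa)I$, which is $o(1)$ by
Proposition \ref{iso}(c) and \eqref{rank}.

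(a) Let $\Pi_0$ be $\Pi$ minus the projection onto the second copy of $\hh_P$. That
projection commutes with $A$, and $\|\Pi_0\|_2<\infty$. With the Fourier transform
taken in $y'$, define
\[
d\mu(\zeta,k,k')=\frac1{w\epsilon}\int
\big\|1_{dk}(K')\hat\Pi_0(y_1,\zeta)1_{dk'}(K')\big\|_{\HS}^2\,dy_1\,d\zeta .
\]
Put $\alpha=k-|\nu+\zeta|^2$ and $\alpha'=k'-|\nu|^2$. Then
\[
\{[\sigma,\Pi]\}^2=C\iint\big|\alpha_+^{1/2}-\alpha_+'^{1/2}\big|^2\,
|\alpha'|^{-1/2}\,d\nu\,d\mu .
\]
We have $|\alpha_+-\alpha'_+|\le d:=|k-k'|+2(k'_+)^{1/2}|\zeta|$. So the first factor
is at most $d^2/\max(d,\alpha,\alpha')$, and it vanishes if $\alpha,\alpha'\le0$. The
sets $\{|\alpha|<s\}$ and $\{|\alpha'|<s\}$ have area at most $2\pi s$. By the
Hardy--Littlewood rearrangement inequality, the $\nu$-integral is at most
\[
C\int_0^\infty\min(d,d^2/s)\,s^{-1/2}\,ds=Cd^{3/2}.
\]

Since $\|[e^{isB'},\Pi]\|_2\le2\|X_s\|_2$, \eqref{moment} gives
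$\int|k-k'|^{3/2}d\mu=o(1)$. Also
\[
\int(k'_+)^{3/4}|\zeta|^{3/2}d\mu\le C\int_{\R^2}|h|^{-7/2}
\big\|(\Pi(\cdot+h)-\Pi)B'^{1/2}\big\|_2^2\,dh .
\]
The squared norm is at most $\|\Pi(\cdot+h)-\Pi\|\,|h|\,\|\nabla\Pi\,B'\|_1$. By
Proposition \ref{iso}(d), this is $o(1)\min(|h|^2,|h|)$. So the integral is $o(1)$.

(c) We have
\[
\BB T-TB=\cc[B,\cc]T+\cc^2[B,T]+(\cc^2-1)TB,\qquad
|c_1^2-1|\,\tau\le C(\tau-\tau^2).
\]
Hence $\|B'UT-UTB\|_2\le C$, with $C$ independent of $\eta$ and $S$. Write
$\varrho(T)^{1/2}=TY$ with $\|Y\|\le C\sqrt\eta$. Let $g$ be Lipschitz with $g(-1)=0$.
Then \eqref{lip} and the admissibility of $T$ give
\[
\Big|\,\|g(K')U\varrho(T)^{1/2}\|_2-\|g(B-1)\varrho(T)^{1/2}\|_2\Big|\le C\sqrt\eta .
\]
The second norm is at most $C$ by Lemma \ref{calculus}(c). Take $g(k)=k+1$ and
$g=g_0$, and use $k_+\ge g_0(k)^2$.
\end{proof}

\section{Counting the eigenvalues}\label{sec:count}

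We call a quantity \emph{negligible} if its modulus is at most
\[
CM^{-1/9}+C_M\eta^{1/4}+C_{M,\eta}S^{-1}+o(1).
\]
We assume that $M$ is large, $\eta\le M^{-4}$ and $S\ge M^8$.

\begin{proposition}\label{count}
Up to a negligible error,
\[
\frac{6\pi^2}{w\epsilon}\,\sN^D_\Omega(E)\le
\Tr F(\kappa)-3M^{1/3}\Tr\varrho(T)g_0(K)^2 .
\]
\end{proposition}

\subsection{A change of unknown}
Let $\mathcal V\subset C_c^\infty(\Omega)$ be a space of dimension $\sN_\Omega^D(E)$ on
which $\mathfrak q(u)=\|\nabla u\|^2-E\|u\|^2$ is negative definite. Norms of
functions include integration in all variables, and a dot means $\partial_{y_1}$.
For $u\in\mathcal V$ put
\[
v=Pu,\qquad v_\perp=u-v,\qquad\tu=Uv,\qquad\tu_-=P_-\tu,
\]
\[
\theta=1(B'\le M^4),\qquad r=M\theta\,\Xi\tu,\qquad\varphi=\sigma^{1/2}(\tu-r).
\]
The Dirichlet condition enters only through $\chi u=u$ and $\dot\chi u=0$. These give
\begin{equation}\label{dir}
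\begin{gathered}
(1-T)v=-P(1-\chi)v_\perp,\qquad(1-T)Bv=P[B,\chi]u,\\
\dot Tv=-P\dot\chi v_\perp,\qquad\langle v,(1-T)v\rangle\le\|v_\perp\|^2 .
\end{gathered}
\end{equation}
In particular $\|\Xi^{1/2}\tu\|\le\|v_\perp\|$, and $r=M\theta Yv_\perp$ for a field
$Y$ with $\|Y\|\le1$.

Errors will be absorbed by
\[
\rr=\tfrac13\|\partial_{y_1}\tu_-\|^2+\|\varsigma\tu\|^2+\|\nabla_yv_\perp\|^2
+\|K_-^{1/2}v_\perp\|^2\ \ge\ S\|v_\perp\|^2 .
\]
Let $\psi:\R\to\mathcal H$ be a test function as in Lemma \ref{prufer}. We call an
error term \emph{harmless} if it is at most
\[
10^{-3}\rr+\langle\varphi,H\varphi\rangle+\langle\psi,H\psi\rangle
\]
for all $\psi$ and all $u$ in a subspace of $\mathcal V$ of codimension at most
$\iota w\epsilon$. Here $H(y_1)\ge0$, $\int\tr H\,dy_1\le\iota w\epsilon$, and $\iota$
is negligible. Fewer than a thousand such terms occur below.

Let $P_{\rm lo}=1(|\nu|^2\le2B')$, $\tu_{\rm lo}=P_{\rm lo}\tu$ and
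$\tu_{\rm hi}=\tu-\tu_{\rm lo}$. On the range of $1-P_{\rm lo}$ we have
$\varsigma^2\ge1+|\nu|^2/2$. Hence
\begin{equation}\label{hi}
\|\nabla_y\tu_{\rm hi}\|^2+\|\tu_{\rm hi}\|^2\le3\rr .
\end{equation}

\begin{lemma}\label{harmless}
The following terms are harmless:
\begin{enumerate}
\item[(a)] $\|Z\tu\|^2$, if $\{Z\}^2$ is negligible;
\item[(b)] $\|Z\tu\|^2$, $\|Zv\|^2$, $\|Z\nabla_{y'}\tu_{\rm lo}\|^2$ and
$\|Z\sigma^{1/2}\psi\|^2$, if $Z$ is a field with $[Z]^2\le1$ negligible;
\item[(c)] $\|Zv_\perp\|^2$, if $Z$ is a field with $\|Z\|_4^4$ negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $\tu=\sigma^{-1/2}\varphi+\tu_-+P_+r$. The first term goes into $H$. The
second is handled by Lemma \ref{BS}(a). For the third, $\|\sigma^{1/2}\theta\|\le M$
gives
\[
\|ZP_+M\theta Y\|_{\HS}\le M^2\|Z|A|^{-1/4}\|_{\HS}.
\]
So Lemma \ref{BS}(a), applied to $v_\perp$, costs a codimension of at most
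$CM^4S^{-1/2}\{Z\}^2w\epsilon\le C\{Z\}^2w\epsilon$.

(b) Integration in $\nu$ gives $\{ZP_{\rm lo}\}+\{Z|\nu|P_{\rm lo}\}\le C[Z]$, so (a)
applies to $\tu_{\rm lo}$. For $\tu_{\rm hi}$, use \eqref{hi} and Lemma \ref{BS}(b).
Note that $Zv=ZU^*\tu$. The last term goes into $H$, by \eqref{nuint}.

(c) This is Lemma \ref{BS}(b).
\end{proof}

\subsection{Proof of Proposition \ref{count}}
We write $\gtrsim$ and $\lesssim$ for inequalities that hold up to harmless terms.
By \eqref{defb},
\[
\mathfrak q(u)\ge\|\nabla_yv\|^2+\|v\|^2-\langle v,Bv\rangle
+\|\nabla_yv_\perp\|^2+\|K_-^{1/2}v_\perp\|^2 .
\]

\emph{Step 1. Passing to $\tu$.} We have
\[
\langle v,(B-\BB)v\rangle=\re\langle(1-\cc)v,B(1+\cc)v\rangle,\qquad
1-c_1(\tau)\le C_\eta(1-\tau)^2 .
\]
So this quantity is at most $C_\eta\|(1-\bar T)v\|\,\|(1-\bar T)B(1+\cc)v\|$. By
\eqref{dir}, it is therefore at most
\[
C_\eta\big(\|v_\perp\|+\|(T-\bar T)v\|\big)
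\big(\|[B,\chi]u\|+\|[B,\cc]v\|+\|(T-\bar T)Bv\|\big).
\]
Apply Young's inequality with weight $10^{-4}S$. The commutators are localized and
acquire the factor $C_\eta S^{-1/2}$, while $T-\bar T$ is small. By Proposition
\ref{iso}(b) and Lemma \ref{harmless}, all terms are harmless. With Proposition
\ref{iso}(c), we obtain $\langle v,Bv\rangle\lesssim\langle\tu,B'\tu\rangle$.

Next,
\[
\|\nabla_{y'}v\|^2\ge\|\nabla_{y'}\tu\|^2
-2\re\langle\nabla_{y'}\tu,(\nabla_{y'}U)v\rangle .
\]
The last term is harmless by Proposition \ref{iso}(d). Indeed, use the factorization
for $\tu_{\rm lo}$, and use \eqref{hi} and $[\nabla U]=o(1)$ for $\tu_{\rm hi}$. Thus
\begin{equation}\label{step1}
\mathfrak q(u)\gtrsim\|\dot v\|^2-\|\sigma\tu\|^2+\rr-\tfrac13\|\partial_{y_1}\tu_-\|^2 .
\end{equation}

\emph{Step 2. The kinetic term.} Let $G=\sigma^{1/2}(1-M\theta\Xi)U$, so that
$\varphi=Gv$. We have
\[
\partial_{y_1}\big(U\varrho(T)v\big)-U\varrho(T)\dot v
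=\dot U\varrho(T)v+U\big(\partial_{y_1}\varpi(T)\big)(1-T)v-U\varpi(T)\dot Tv .
\]
By \eqref{dir}, Lemma \ref{slow}(a) and Proposition \ref{iso}(d), the right side
equals $Y_1K_-^{1/2}v_\perp$ for a field $Y_1$ with $\|Y_1\|_2=o(1)$. Hence
$\varphi\in H^1(\R;\mathcal H)$ and
\[
\dot\varphi=G\dot v+\sigma^{1/2}\dot Uv-M\sigma^{1/2}\theta Y_1K_-^{1/2}v_\perp .
\]
The pairings of the last two terms with $\psi$ are harmless. For the first, factor
$\dot U$. For the second, put a multiple of $\|Y_1^*\theta\sigma^{1/2}\psi\|^2$ into
$H$. Therefore
\[
\|\dot v\|^2\gtrsim2\re\langle\psi,\dot\varphi\rangle-\|G^*\psi\|^2+\|\dot v-G^*\psi\|^2 .
\]

Since $\partial_{y_1}\tu=U\dot v+\dot Uv$,
\[
\tfrac13\|\partial_{y_1}\tu_-\|^2\le\|\dot v-G^*\psi\|^2+\|P_-UG^*\psi\|^2+\|\dot Uv\|^2 .
\]
Here
\[
P_-UG^*=-P_-[\sigma,\Pi]\sigma^{-1/2}P_+-MP_-\Xi\theta\sigma^{1/2}.
\]
By Proposition \ref{spec}(a),(c), \eqref{nuint} and $\|\Xi\|\le3\eta$, the integral of
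its squared Hilbert--Schmidt norm is at most $(o(1)+CM^2\eta)w\epsilon$. So the last
two terms above are harmless.

With $\theta'=1-\theta$ we have $\theta\Xi+\Xi\theta\ge\Xi-\theta'\Xi\theta'$, and so
\[
GG^*\le\sigma^{1/2}\big(\Pi-M\Xi+M\theta'\Xi\theta'+M^2\theta\Xi^2\theta\big)\sigma^{1/2}.
\]
The last two terms have integrated trace at most $C(M^{-1}+M^2\eta)w\epsilon$, by
Proposition \ref{spec}(c). Put
\[
\sB_0=\sigma^{1/2}\Pi\sigma^{1/2},\qquad J_1=\Xi^{1/2}\sigma^{1/2},\qquad
J_2=\Xi^{1/2}\sigma^{-1/2}P_+ .
\]
We have shown that
\begin{equation}\label{step2}
\|\dot v\|^2-\tfrac13\|\partial_{y_1}\tu_-\|^2\gtrsim
2\re\langle\psi,\dot\varphi\rangle-\langle\psi,(\sB_0-MJ_1^*J_1)\psi\rangle .
\end{equation}

\emph{Step 3. The potential term.} Since $\Pi\tu=\tu$,
\begin{align*}
\|\sigma\tu\|^2&\le\|\sigma(\tu-r)\|^2+2\re\langle\sigma^2\tu,r\rangle\\
&\le\langle\varphi,\sB_0\varphi\rangle+2\|[\sigma,\Pi]\tu\|^2+2\|\sigma r\|^2
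+2M\|\Xi^{1/2}\theta\sigma^2\tu\|\,\|v_\perp\| .
\end{align*}
The commutator term is harmless by Proposition \ref{spec}(a). Next,
$\|\sigma r\|^2\le M^6\|v_\perp\|^2\le M^{-2}\rr$. The last term is harmless by Young's
inequality with weight $10^{-4}S$, because $\{\Xi^{1/2}\theta\sigma^2\}^2\le CM^2$.

We claim that $M\|J_2\varphi\|^2$ is also harmless. Indeed,
$J_2\varphi=\Xi^{1/2}(\tu-P_+r-\tu_-)$, and the first two terms have norm at most
$2M\|v_\perp\|$. For the third, let $P_0=1(-\sqrt\eta<A<0)$. Then
\[
\|\Xi^{1/2}(\tu_--P_0\tu)\|^2\le3\sqrt\eta\,\|\varsigma\tu\|^2,
\]
\[
\{\Xi^{1/2}P_0\}^2\le C\eta^{1/4}\Tr\Xi\,1(K'>-\tfrac12)\le C\eta^{1/4}.
\]
This proves the claim. Consequently
\begin{equation}\label{step3}
\|\sigma\tu\|^2\lesssim\langle\varphi,(\sB_0-MJ_2^*J_2)\varphi\rangle .
\end{equation}

\emph{Step 4. Conclusion.} Let $H$ be the sum of the operators produced by all the
harmless terms, and let $\gamma=M^{1/3}$. Set
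\[
\sB=\sB_0+H-\gamma(J_1^*J_2+J_2^*J_1)+\frac{\gamma^2}M(J_1^*J_1+J_2^*J_2).
\]
Completing the square gives $\sB\ge\sB_0+H-MJ_i^*J_i$ for $i=1,2$. In particular
$\sB\ge0$, because $M\Xi\le\Pi$.

By \eqref{step1}--\eqref{step3}, $\mathfrak q(u)\ge\mathfrak p(\varphi)$ on a subspace of
$\mathcal V$ whose codimension is a negligible multiple of $w\epsilon$. The map
$u\mapsto\varphi$ is injective there, since $\mathfrak p(0)=0$. Lemma \ref{prufer}
bounds the dimension of this subspace by $\frac1\pi\int\tr\sB\,dy_1$. By \eqref{nuint},
\[
\int\tr\sB_0\,dy_1=\frac{w\epsilon}{6\pi}\Tr\Pi F(K'),\qquad
\int\tr J_1^*J_2\,dy_1=\frac{w\epsilon}{4\pi}\Tr\Xi K'_+ ,
\]
and $\int\tr J_i^*J_i\,dy_1\le Cw\epsilon$. Proposition \ref{spec}(b),(c) completes the
proof.\qed

\section{Proof of Theorem \ref{exit}}\label{sec:exit}

Write $\mathcal Lg=t\int g(k)e^{-tk}\,dk$. Before choosing $M$, fix a smooth $f$ that
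vanishes on $(-\infty,0]$ and satisfies
\[
f''\in C_c^\infty(0,\infty),\qquad0\le f''\le F'',\qquad
\mathcal Lf\ge(1-\delta/2)\mathcal LF .
\]
For $E'\in\R$, let $K_{E'}=E'+\Delta_z$ and $w(E')=L_{0,m}(E')_+^{m/2}$. Define
\[
\sJ(E')=\int\tr\big[\chi f(K_{E'})-f\big(\chi b(K_{E'})\chi-1\big)\big]\,dy .
\]
This is nonnegative by \eqref{berezin}.

\subsection{Returning to the characteristic function}

\begin{lemma}\label{back}
\[
\Tr F(\kappa)\le\Tr\chi F(K)-\frac{\sJ(E)}{w\epsilon}
+C\Tr\varrho(T)F(K)+C\sqrt\eta+o(1).
\]
\end{lemma}

\begin{proof}
Let $T_s=T+s(\bar T-T)$, and let $\phi$ be $c_1$ or $c_1^2$. The divided differences
of $\phi$ at $(\tau,\tau')$ are bounded by $C_\eta(|\tau-\tau'|+\tau-\tau^2)$.
Differentiating in $s$ and using $\|T-\bar T\|_2=o(1)$, we find that
\begin{equation}\label{swap}
\Tr\big(\phi(\bar T)-\phi(T)\big)X=o(1)
\end{equation}
whenever $\|[T_s,X]\|_2+\|(T_s-T_s^2)X\|_2=O(1)$ for $0\le s\le1$.

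The function $F-f$ is convex. By \eqref{berezin}, \eqref{swap} and \eqref{rho},
\begin{align*}
\Tr(F-f)(\kappa)&\le\Tr\cc^2(F-f)(K)\\
&\le\Tr\chi(F-f)(K)+\Tr\varrho(T)F(K)+o(1).
\end{align*}

The map $Y\mapsto\tr f(YBY-1)$ is convex on self-adjoint operators. So
\[
\Tr f(\kappa)\le\Tr f\big(c_1(T)Bc_1(T)-1\big)+2\re\Tr\big(\cc-c_1(T)\big)X,
\]
where $X=f'(\kappa)\cc B$. Since $\|\cc B(1-\cc)\|_2=O(1)$, the field $X$ differs from
$\BB f'(\BB-1)$ by a field of $2$-norm $O(1)$. The latter is a Lipschitz function of
$\BB$ that vanishes at $0$. Moreover
$\|[T_s,\BB]\|_2+\|(T_s-T_s^2)\BB\|_2=O(1)$. Thus \eqref{swap} applies.

Let $T'=T+\varrho(T)$. By \eqref{rho}, monotonicity and convexity,
\begin{align*}
\Tr f(\kappa)&\le\Tr f(aT'a-1)+o(1)\\
&\le\Tr f(a\chi a-1)+\Tr a\varrho(T)a\,f'(aT'a-1)+o(1).
\end{align*}
The operators $a\chi a$ and $\chi B\chi$ have the same nonzero eigenvalues. It remains
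to bound the last trace. We have $f'\le Cg_0^2$, and
\[
Ta\,(aT'a)-B\,Ta=T[B,T']a+T(T'-1)Ba+[T,B]a
\]
has $2$-norm at most $C$. Arguing as in Proposition \ref{spec}(c), we get
\[
\|\varrho(T)^{1/2}a\,g_0(aT'a-1)\|_2\le\|\varrho(T)^{1/2}g_0(K)a\|_2+C\sqrt\eta .
\]
Since $g_0^2b\le2F$, the lemma follows.
\end{proof}

\subsection{Comparison with the exit volume}

\begin{lemma}\label{laplace}
$\sJ(E)/w\ge\mathcal Lf\cdot\sP_j(\Omega,t)-o(1)\,\epsilon$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We show that, uniformly for $|E'-E|\le n^{2/3}$,
\begin{equation}\label{flat}
\frac{\sJ(E')}{w(E')}=\frac{\sJ(E)}w+o(1)\,\epsilon .
\end{equation}
Lemma \ref{calculus}(a) holds uniformly at these energies, with $w(E')$ in place of
$w$. In this step $K$ stands for $K_{E'}$. With $h(x)=f(x-1)$, we have
$\sJ=\int\tr[\chi h(B)-h(\chi B\chi)]\,dy$.

First we truncate $b$. Let $b_N$ be $b$ times a smooth cutoff at scale $N$, equal to
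$1$ on $(-\infty,N]$ and to $0$ on $[2N,\infty)$. Let $B_s$ interpolate linearly
between $b(K)$ and $b_N(K)$. The $s$-derivative of the integrand is
\[
\tr\chi\,\partial_sB_s\,\big[h'(B_s)\chi-\chi h'(\chi B_s\chi)\big].
\]
On $[0,\infty)$, $h'$ is a constant plus a $C_c^\infty$ function. By Duhamel's formula,
this derivative is a rapidly convergent integral of terms bounded by
\[
\|[\chi,e^{i\tau B_s}\partial_sB_s]\|_{\HS}\,\|[\chi,B_s]\|_{\HS}.
\]
The symbol in the first commutator has derivative at most $C(1+|\tau|)k^2/N$. So
replacing $b$ by $b_N$ changes $\sJ(E')$ by at most $Cw(E')\epsilon/N$. By \eqref{LS},
we may then replace $h$ by a polynomial vanishing at $0$, with the same error.

It now suffices to prove \eqref{flat} for
\[
\Phi(E')=\int\tr\big[\chi g_1(K)\cdots\chi g_l(K)-\chi\,(g_1\cdots g_l)(K)\big]\,dy,
\qquad g_i\in C_c^\infty(\R).
\]
Removing the inner factors $\chi$ one at a time gives $|\Phi|\le Cw(E')\epsilon$.

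Write the first trace as an integral over frequencies $\xi_1,\dots,\xi_l$. The Fourier
kernels of $\chi$ are invariant under simultaneous translation of all the $\xi_i$.
Integrate by parts along this translation, with the vector field $\xi_1$, whose
divergence is $m$. Then use
\[
2\xi_1\cdot\xi_i=2E'-K(\xi_1)-K(\xi_i)-|\xi_1-\xi_i|^2,
\]
\[
|\xi_1-\xi_i|^2=-\sum_{i'<i\le i''}(\xi_{i'}-\xi_{i'+1})\cdot(\xi_{i''}-\xi_{i''+1}),
\qquad\xi_{l+1}=\xi_1 .
\]
Do the same for the second trace, in which all $\xi_i$ coincide. It follows that
$m\Phi-2E'\Phi'$ is a finite sum of terms of two kinds. The first kind has the same
form as $\Phi$. In the second, two different factors $\chi$ are replaced by
$\partial_{z_e}\chi$, and $e$ is summed. Take $g\in C_c^\infty$ equal to $1$ on all the
supports. Terms of the second kind are bounded by
\[
C\sum_e\int\|g(K)(\partial_{z_e}\chi)g(K)\|_{\HS}^2\,dy\le Cw(E')\epsilon ,
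\]
by \eqref{HSformula} and \eqref{zeta}. Hence $|(\Phi/w(E'))'|\le C\epsilon/n$, and
\eqref{flat} follows.

\emph{Step 2.} By \eqref{defb}, for $s\ge0$,
\[
b(k)-1-s\le\max(k-s,-\tfrac12)\le\tfrac12\big(e^{2(k-s)}-1\big).
\]
Let $e^{-2\mu_i}$ be the nonzero eigenvalues of $\chi e^{2\Delta_z}\chi$ on a slice. By
min--max, $\chi b(K_{E'})\chi-1$ has at most $\#\{i:E'-\mu_i>s\}$ eigenvalues above
$s$. So
\[
\tr f\big(\chi b(K_{E'})\chi-1\big)\le\sum_if(E'-\mu_i).
\]
Integrate against $te^{-tE'}dE'$, and recall that $t=2j$. This gives
\[
(4\pi t)^{\frac m2}\,t\!\int\sJ(E')e^{-tE'}dE'\ge\mathcal Lf\cdot\sP^z,
\]
where
\[
\sP^z=|\Omega|-(4\pi t)^{\frac m2}\!\int\tr(\chi e^{2\Delta_z}\chi)^j\,dy .
\]

The measure $(4\pi t)^{m/2}t\,w(E')e^{-tE'}dE'$ is a Gamma probability distribution
with mean $E+O(1)$. Its mass outside $|E'-E|\le n^{2/3}$ is $O(e^{-cn^{1/3}})$ for some
$c>0$. For every $E'$, \eqref{LS} and \eqref{HSformula} give the crude bound
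\[
0\le\sJ(E')\le C(E'+2)^2w(E'+2)\,\epsilon .
\]
So the tails contribute $o(1)\epsilon$, and \eqref{flat} yields
$\sJ(E)/w\ge\mathcal Lf\cdot\sP^z-o(1)\epsilon$.

\emph{Step 3.} Write $X_{2i}=(Y_i,Z_i)\in\R^3\times\R^m$. Then $\sP^z$ is the exit volume
with every $Y_i$ replaced by $0$. We make these replacements one at a time. Given all
the other variables, $Z_i$ is Gaussian with covariance $2$ and some mean $\bar Z$. So
each replacement changes the exit volume by
\[
\pm\EE\int\chi_*(x)\,u(x+(0,\bar Z))\,dx,\qquad
u=e^{\Delta_z}\big(\chi(\cdot+(Y_i,0))-\chi\big),
\]
where $\chi_*$ is a product of $j-1$ translates of $\chi$. By \eqref{generic},
\[
\|u\|_{L^2}^2+|\langle\chi,u\rangle|\le C|Y_i|^2\epsilon/n .
\]
All the translations are centred Gaussians with covariance at most $C$. Hence
$\EE\|\chi_*-\chi(\cdot+(0,\bar Z))\|_{L^2}^2\le C\epsilon$. By Cauchy--Schwarz,
$|\sP^z-\sP_j(\Omega,t)|\le Cn^{-1/2}\epsilon$.
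\end{proof}

\begin{proof}[Proof of Theorem \ref{exit}]
Let $\gamma=M^{1/3}$, and let $C_0$ be the constant in Lemma \ref{back}. By Young's
inequality,
\[
C_0F\le3\gamma g_0^2+C\gamma^{-1/3}b^2 .
\]
Also $\Tr\varrho(T)B^2\le C$ by Lemma \ref{calculus}(c). So the negative term in
Proposition \ref{count} absorbs $C_0\Tr\varrho(T)F(K)$, up to a negligible error. With
Lemmas \ref{back} and \ref{laplace}, we get
\[
\sN_\Omega^D(E)\le\frac{w\epsilon}{6\pi^2}\Tr\chi F(K)
-\frac w{6\pi^2}\big(\mathcal Lf\cdot\sP_j(\Omega,t)-\iota\epsilon\big)
\]
for a negligible $\iota$. Since $L_{0,3}=1/(6\pi^2)$, the first term equals
$L_{0,n}E^{n/2}|\Omega|$. Moreover
\[
L_{0,n}E^{n/2}=\frac w{6\pi^2}\big(\mathcal LF+o(1)\big).
\]
Choose $M$, $\eta$, $S$ and $n_0$, in this order, so that $\iota$ is small enough. Then
\eqref{epsP} gives the theorem for bounded $\Omega$.

For general $\Omega$, apply this to the intersections of $\Omega$ with large balls. The
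counting functions, volumes and exit volumes all converge.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{shapes}}\label{sec:end}

Let $\mathsf m_j$ be the maximum of a standard one-dimensional Brownian bridge on
$[0,1]$ over the times $i/j$, $0\le i\le j$. The maximum over all times has mean
$\sqrt{\pi/8}$. So $\EE\mathsf m_j\to\sqrt{\pi/8}$ as $j\to\infty$. By Stirling's formula,
\begin{equation}\label{stirling}
\frac{L_{0,n-1}}{4L_{0,n}}=(1+o(1))\sqrt{\frac{\pi n}8}\qquad(n\to\infty).
\end{equation}
In this section $t=n/(2\lambda)$, so that $\sqrt{2t}=\sqrt{n/\lambda}$.

\begin{proof}[Proof of Theorem \ref{main}]
The Brascamp--Lieb--Luttinger inequality \cite{BLL74} says that an integral of a product
of nonnegative functions of linear forms does not decrease when each function is replaced
by its symmetric decreasing rearrangement. Applied to
$\tr(1_\Omega e^{t\Delta/j}1_\Omega)^j$, it gives $\sP_j(\Omega,t)\ge\sP_j(\Omega^*,t)$.

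Let $\rho$ be the radius of $\Omega^*$, and put $s=n^{3/2}/(\rho\sqrt\lambda)$. A bridge
started at $x\in\Omega^*$ is outside $\Omega^*$ whenever its component along $x/|x|$
exceeds $\rho$. Hence
\[
\frac{\sP_j(\Omega^*,t)}{|\Omega|}
\ge\EE\Big[1-\Big(1-\frac{\sqrt{2t}\,\mathsf m_j}\rho\Big)_+^n\Big]
\ge\EE\big[1-e^{-s\mathsf m_j}\big].
\]
The last expression is increasing in $s$ and has slope $\EE\mathsf m_j$ at $s=0$. So for
every $\delta'>0$ it is at least
\[
\min\big((1-\delta')s\,\EE\mathsf m_j,\ c(j,\delta')\big),\qquad c(j,\delta')>0 .
\]
On the other hand, \eqref{stirling} gives
\[
\frac{\frac14L_{0,n-1}|\partial\Omega^*|\lambda^{\frac{n-1}2}}
{L_{0,n}|\Omega|\lambda^{\frac n2}}=(1+o(1))\sqrt{\frac\pi8}\;s .
\]
Take $j$ large and $\delta'$ small, and apply Theorem \ref{exit} with $\delta'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{shapes}]
Part (1) follows by inverting Theorem \ref{main} and formula \eqref{weyl} for $\mathbb B$.

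For the other parts, we claim that if $\Omega_k\to\Omega_\infty$ locally in measure and
$t_k\to0$, then
\begin{equation}\label{liminf}
\liminf_{k\to\infty}\frac{\sP_j(\Omega_k,t_k)}{\sqrt{2t_k}}
\ge\EE\mathsf m_j\cdot\Per(\Omega_\infty).
\end{equation}
The exit volume is the value at $u=1_\Omega$ of the functional
\[
u\mapsto\EE\int\max_{0\le i\le j}\big(u(x)-u(x+X_{it/j})\big)\,dx .
\]
This functional is convex and translation invariant. So it does not increase when $u$ is
convolved with a smooth, compactly supported probability density $\phi$. The functions
$1_{\Omega_k}*\phi$ converge in $C^1_{\rm loc}$. By Fatou's lemma, the left side of
\eqref{liminf} is at least
\[
\EE\mathsf m_j\int|\nabla(1_{\Omega_\infty}*\phi)| .
\]
Letting $\phi$ concentrate at the origin proves \eqref{liminf}.

Part (3) follows from Theorem \ref{exit}, \eqref{stirling} and \eqref{liminf} with
$\Omega_k=\Omega$. For (2), take $\lambda=\lambda_k(\mathbb B)+1$. By \eqref{weyl} for
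$\mathbb B$, as $k\to\infty$,
\[
\sN^D_{\Omega_k}(\lambda)\ge k\ge L_{0,n}\lambda^{\frac n2}
-(\tfrac14+o(1))L_{0,n-1}|\partial\mathbb B|\lambda^{\frac{n-1}2}.
\]
Theorem \ref{exit}, applied with $\delta'$, and \eqref{liminf} now give
\[
(1-\delta')\sqrt n\;\EE\mathsf m_j\cdot\Per(\Omega_\infty)
\le\frac{L_{0,n-1}}{4L_{0,n}}\,|\partial\mathbb B| .
\]
Take $j$ large and $\delta'$ small, and use \eqref{stirling}.
\end{proof}

\end{document}
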